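\documentclass[a4paper]{article}
\usepackage[a4paper,total={6in,9in}]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all,cmtip]{xy}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{thmintro}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\ep}{\varepsilon}
\newcommand{\be}{{\boldsymbol{\varepsilon}}}
\newcommand{\bd}{{\boldsymbol{\delta}}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
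\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\rad}{rad}

\title{Hall bimonoidal categories and the representations of general linear groups over finite rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Replacing functions by local systems turns a Hall algebra into a monoidal category, but in general its product and coproduct are only laxly compatible. We show that they become compatible up to coherent isomorphism once the product is cut down to the image of the natural intertwiner. This holds for every idempotent complete additive category with finite Hom sets, with no homological hypothesis.

As a consequence, the Green--Zelevinsky classification of the irreducible representations of $\GL_n(\F_q)$ in terms of cuspidal ones extends to the unit group of every finite ring, and to $\GL_n(\Z_p)$. This proves the bialgebra conjecture of Crisp--Meir--Onn. The main tool is a substitute for the orbit method valid in every characteristic: the stabiliser of any irreducible representation of a congruence subgroup is the unit group of a subring.
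\end{abstract}

\tableofcontents

\section{Introduction}

Green \cite{Green95} proved that the Hall algebra of a hereditary category is a twisted bialgebra. Building on Dyckerhoff's account of this theorem \cite{D15}, Penney \cite{Penney} showed that every double $2$-Segal space carries a lax bialgebra structure, and proposed to obtain new bimonoidal categories by linearising it with local systems. The model for such a category is $\bigoplus_n\Rep\GL_n(\F_q)$. There the compatibility of product and coproduct is an isomorphism, the Mackey formula. Zelevinsky \cite{Zel} deduced from this one fact the classification of the irreducible representations in terms of cuspidal ones, which goes back to Green \cite{Green55}. In this paper we obtain the same structure with vector spaces replaced by an arbitrary additive category.

Let $\cA$ be an essentially small, idempotent complete additive category with finite Hom sets. The finitely supported local systems on its groupoid of objects form the category
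\begin{equation*}
\cH(\cA)=\bigoplus_{[M]}\Rep\Aut(M).
\end{equation*}
For $M=M_1\oplus M_2$ the group $G=\Aut(M)$ has subgroups
\begin{equation*}
L=\Aut(M_1)\times\Aut(M_2),\qquad U=1+\Hom(M_2,M_1),\qquad V=1+\Hom(M_1,M_2).
\end{equation*}
The Hall product for the split exact structure sends $\sigma\in\Rep L$ to $\Ind_{LU}^G\sigma$, and the Hall coproduct takes $U$-invariants. These are not compatible in general. For free $\Z/p^2$-modules, the square of the trivial representation of $\GL_1$ is the permutation representation on the projective line over $\Z/p^2$. Its endomorphism algebra has dimension $3$, whereas the bialgebra axiom predicts $2$.

There is, however, an intertwiner $\Ind_{LU}^G\sigma\to\Ind_{LV}^G\sigma$ between the Hall products taken in the two orders, given by averaging. We call its image the \emph{reduced product} $\mu(\sigma)$. The adjoint \emph{reduced coproduct} $\Delta$ sends $\pi\in\Rep G$ to $e_Ue_V\pi$, where $e_U$ and $e_V$ are the averaging idempotents. Over a field the intertwiner is invertible \cite{HL}, so nothing has changed. In the example above, passing to the image discards one of the three constituents. These functors were introduced by Crisp--Meir--Onn \cite{CMO1}, extending work of Dat \cite{Dat}.

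By a \emph{bimonoidal category} we mean a linear category with a product and a coproduct which satisfy the bialgebra axioms up to coherent isomorphism. Precisely, it is a pseudomonoid in the $2$-category of comonoidal categories and strong comonoidal functors. Our main result is the following.

\begin{thmintro}\label{Thm:Main}
For every essentially small, idempotent complete additive category $\cA$ with finite Hom sets, the reduced product and coproduct make $\cH(\cA)$ canonically a bimonoidal category.
\end{thmintro}

An irreducible representation $c$ of $\Aut(M_c)$, with $M_c\neq0$, is \emph{cuspidal} if $e_Ue_Vc=0$ for every decomposition of $M_c$ into two non-zero summands. Let $\Lambda$ be the Hopf algebra of symmetric functions.

\begin{thmintro}\label{Thm:Class}
There is an isomorphism of Hopf algebras $K_0(\cH(\cA))\cong\bigotimes_c\Lambda$, with one factor for each cuspidal $c$, under which the irreducible representations correspond to the products of Schur functions. Thus $\Irr\Aut(M)$ is in bijection with the partition-valued functions $\lambda$ on cuspidals such that $\bigoplus_cM_c^{\oplus|\lambda(c)|}\cong M$.

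The same holds for the smooth representations of the groups $\GL_n(\fo)$, for every compact discrete valuation ring $\fo$.
\end{thmintro}

For $\GL_n(\fo)$ and its congruence quotients, the bialgebra property was conjectured by Crisp--Meir--Onn \cite{CMO3}, who proved it on a large subalgebra. They had earlier treated the principal series over finite commutative rings \cite{CMO2} and the Iwahori subgroups of $\GL_n$ \cite{CMO1}. To our knowledge the general case has remained open. Theorem \ref{Thm:Class} also covers the automorphism groups of finite abelian groups, and of quiver representations or coherent sheaves on projective varieties over finite fields. We count the cuspidal representations and describe their shape, but we do not list them.

The proof proceeds by Clifford theory, and the difficulty is to control the stabilisers that occur. Let $J$ be a nilpotent ideal of a finite ring $A$. If $J^2=0$, a character of $1+J$ is an additive character $\xi$ of $J$, and its stabiliser is the unit group of the ring of all $a$ with $\xi(ax)=\xi(xa)$ for $x\in J$. Kirillov's orbit method gives a similar description when the characteristic is large compared with the nilpotency index of $J$. We show that the conclusion needs neither assumption.

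\begin{thmintro}\label{Thm:Inertia}
Let $J$ be a nilpotent ideal of a finite ring $A$. The stabiliser in $A^\times$ of any irreducible representation $\rho$ of $1+J$ is the unit group of a canonical subring $A_\rho\supset J$.
\end{thmintro}

Iterating this theorem determines the group algebra up to Morita equivalence, also in the modular case.

\begin{thmintro}\label{Thm:Morita}
Let $A$ be a ring of order a power of $p$, and $k$ an algebraically closed field of characteristic different from $p$. Then $k[A^\times]$ is a product of matrix algebras over group algebras of the form $k[\prod_j\GL_{n_j}(\F_{q_j})]$, where the $q_j$ are powers of $p$.
\end{thmintro}

\paragraph{Outline.} Section \ref{Sec:Functors} recalls the reduced functors and expresses their compatibility as the adjointability of a square attached to a finite ring. Section \ref{Sec:Inertia} contains the main new construction, an additive category whose objects are irreducible representations of congruence subgroups, and proves Theorem \ref{Thm:Inertia}. In Section \ref{Sec:Mackey} we prove adjointability by induction on the order of the ring. Theorems \ref{Thm:Main}, \ref{Thm:Class} and \ref{Thm:Morita} are deduced in Section \ref{Sec:Hall}.

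\paragraph{Notational conventions and group-theoretic preliminaries.} Rings and subrings are unital. Representations are complex and finite dimensional unless stated otherwise. For a finite group $H$ we write $e_H=|H|^{-1}\sum_{h\in H}h$, and $e_\rho\in\C[H]$ for the central idempotent of $\rho\in\Irr H$.

Let $N$ be normal in a finite group $G$ and let $\rho\in\Irr N$. We write $G_\rho$ for the stabiliser of $\rho$ and $\pi_\rho=e_\rho\pi$ for the isotypic component of $\pi\in\Rep G$. For a subgroup $H\subset G$ we put $H_N=H\cap N$ and $H_\rho=H\cap G_\rho$. We use the following standard results.
\begin{enumerate}
\item[(F1)] (Clifford, Gallagher; \cite{Isaacs} 6.11, 6.17) The functors $\pi\mapsto\pi_\rho$ identify $\Rep G$ with the sum, over orbit representatives $\rho$, of the categories of $\rho$-isotypic representations of $G_\rho$. If $\rho$ extends to a representation $\tilde\rho$ of $G$, then $\tilde\rho\otimes-$ identifies $\Rep(G/N)$ with the $\rho$-isotypic representations of $G$.
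\item[(F2)] (\cite{Isaacs} 8.16, 11.7, 11.31) A $G$-invariant $\rho$ extends to $G$ if $|N|$ and $|G/N|$ are coprime, or if $G/N$ has trivial Schur multiplier, or if for every prime $\ell$ it extends to the preimage of a Sylow $\ell$-subgroup of $G/N$.
\item[(F3)] (Glauberman; \cite{Isaacs} 13.1) An automorphism $s$ of $N$ of order prime to $|N|$ fixes exactly $|\Irr C_N(s)|$ elements of $\Irr N$.
\item[(F4)] (\cite{Steinberg}) For $m\geq5$ the group $\SL_m(\F_q)$ is perfect with trivial Schur multiplier. Hence so is any product of such groups.
\end{enumerate}

\section{Reduced induction and restriction}\label{Sec:Functors}

Every statement about a single object $M$ of $\cA$ is a statement about the finite ring $\End(M)$, so until Section \ref{Sec:Hall} we work with rings. We define the reduced functors in Section \ref{Sec:Def}, formulate their compatibility in Section \ref{Sec:Square}, and study them for congruence subgroups in Section \ref{Sec:Cong}. Lemmas \ref{Lem:Basic} and \ref{Lem:Iwahori} are due to Crisp--Meir--Onn \cite{CMO1}; we include their short proofs.

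\subsection{The functors}\label{Sec:Def}

Let $A$ be a finite ring and $G=A^\times$. A \emph{decomposition} is a sequence $\be=(\ep_1,\dots,\ep_k)$ of orthogonal idempotents, possibly zero, with sum $1$. It determines the subring $A_\be=\bigoplus_a\ep_aA\ep_a$ and the groups
\begin{equation*}
L_\be=A_\be^\times,\qquad U_\be=1+\bigoplus_{a<b}\ep_aA\ep_b,\qquad V_\be=1+\bigoplus_{a>b}\ep_aA\ep_b,\qquad X_{ab}=1+\ep_aA\ep_b\quad(a\neq b).
\end{equation*}
We drop the subscript $\be$ when it is clear. A single idempotent $\ep$ stands for the decomposition $(\ep,\ep^\perp)$, where $\ep^\perp=1-\ep$. Since $L$ normalises $U$ and $V$, it commutes with $e_U$ and $e_V$.

\begin{defn}
The \emph{reduced restriction} of $\pi\in\Rep G$ and the \emph{reduced induction} of $\sigma\in\Rep L$ are
\begin{equation*}
r_\be\pi=e_Ue_V\pi\in\Rep L,\qquad i_\be\sigma=\C[G]e_Ue_V\otimes_{\C[L]}\sigma\in\Rep G.
\end{equation*}
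\end{defn}

Thus $i_\be\sigma$ is the image of the map $\Ind_{LU}^G\sigma\to\Ind_{LV}^G\sigma$ given by right multiplication by $e_V$. By semisimplicity $\Hom_G(\C[G]a,\pi)=a\pi$ for every $a\in\C[G]$, so $i_\be$ is left adjoint to $r_\be$.

\begin{lem}\label{Lem:Basic}
Let $\pi\in\Rep G$.
\begin{enumerate}
\item Suppose that $\bd$ is obtained from $\be$ by summing groups of consecutive terms, so that $\be$ is also a decomposition of $A_\bd$. Then $r_\be\pi=r_\be(r_\bd\pi)$ as subspaces of $\pi$.
\item Suppose that $\be'$ is obtained from $\be$ by exchanging $\ep_a$ and $\ep_{a+1}$, and let $X=X_{a+1,a}$. Then $e_X$ restricts to an isomorphism of $L$-modules $b:r_\be\pi\to r_{\be'}\pi$.
\end{enumerate}
\end{lem}
\begin{proof}
Write $U_\be=U'U_\bd$ and $V_\be=V'V_\bd$ with $U',V'\subset L_\bd$. Since $V'$ normalises $U_\bd$ we have $e_{U_\be}e_{V_\be}=e_{U'}e_{V'}e_{U_\bd}e_{V_\bd}$, which is (1).

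For (2), let $\bd$ merge the two exchanged terms, and put $Y=X_{a,a+1}$ and $\sigma=r_\bd\pi$. Give $\sigma$ an invariant inner product and let $T=e_Xe_Y$. By (1), $r_\be\pi=T^*\sigma$ and $r_{\be'}\pi=T\sigma$. On $T^*\sigma$ the operator $e_X$ agrees with $T$, and $T$ maps $T^*\sigma$ bijectively onto $T\sigma$.
\end{proof}

We call $b$ the \emph{exchange isomorphism}.

\subsection{The Mackey square}\label{Sec:Square}

Let $\cC_n(A)$ be the category of $G$-equivariant vector bundles on the finite set of $n$-tuples of commuting idempotents of $A$. Thus $\cC_0(A)=\Rep G$, and an object of $\cC_1(A)$ is an equivariant family of representations $\sigma_\ep\in\Rep L_\ep$. Define functors
\begin{equation*}
\vcenter{\xymatrix{\cC_0(A)\ar[r]^-r\ar[d]_-r&\cC_1(A)\ar[d]^-{r'}\\ \cC_1(A)\ar[r]_-{r''}&\cC_2(A)}}
\qquad
(r\pi)_\ep=r_\ep\pi,\quad(r'\sigma)_{\ep,\phi}=r_\phi\sigma_\ep,\quad(r''\sigma)_{\ep,\phi}=r_\ep\sigma_\phi.
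\end{equation*}
By Lemma \ref{Lem:Basic}, the fibre of $r'r\pi$ at $(\ep,\phi)$ is the reduced restriction of $\pi$ along
\begin{equation}\label{Eq:Four}
(\ep\phi,\ \ep\phi^\perp,\ \ep^\perp\phi,\ \ep^\perp\phi^\perp),
\end{equation}
and that of $r''r\pi$ is obtained by exchanging the two middle terms. We therefore have an isomorphism $b:r'r\Rightarrow r''r$. All four categories are semisimple with finitely many simple objects, so $r$ and $r''$ have left adjoints $i$ and $i''$.

\begin{defn}
The square above, together with $b$, is the \emph{Mackey square} $\cM(A)$. It is \emph{adjointable} if the mate
\begin{equation*}
m:\ i''r'\Rightarrow i''r'ri\overset{b}{\Rightarrow}i''r''ri\Rightarrow ri
\end{equation*}
is an isomorphism.
\end{defn}

Adjointability is invariant under equivalence of squares, and under composing $b$ with an automorphism of the identity functor of $\cC_2$. A direct sum of squares is adjointable if and only if each summand is. The Mackey square of a product of two rings is the tensor product of their Mackey squares, so it is adjointable if both of these are.

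\begin{lem}\label{Lem:Field}
If $A$ is semisimple then $\cM(A)$ is adjointable.
\end{lem}
\begin{proof}
We may take $A=M_n(\F_q)$. Howlett--Lehrer \cite{HL} proved that $e_U:\pi^V\to\pi^U$ is bijective. Hence $r_\ep\pi=\pi^{U_\ep}$, and $i_\ep$ is Harish-Chandra induction. The classical Mackey formula, which is the Hopf axiom in (\cite{Zel} \S9), says that $i''r'\sigma$ and $ri\sigma$ are abstractly isomorphic. It remains to see that $m$ is surjective at each $\phi$.

The representation $i\sigma$ is spanned by the images of the units $\eta_\ep:\sigma_\ep\to(i\sigma)^{U_\ep}$, as $\ep$ ranges over all idempotents. The image of $\eta_\ep$ depends only on the $U_\ep$-conjugacy class of $\ep$, that is, on the subspace $\ep\F_q^n$. Every subspace has a $U_\phi$-translate which is preserved by $\phi$, and is then the image of an idempotent commuting with $\phi$. So $(ri\sigma)_\phi=e_{U_\phi}i\sigma$ is spanned by the vectors $e_{U_\phi}\eta_\ep(v)$ with $\ep\phi=\phi\ep$.

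For such $\ep$ the abelian group $U_\phi$ is the product of $U_\phi\cap U_\ep$, $U_\phi\cap L_\ep$ and the group $X$ defining $b$. Hence $e_{U_\phi}\eta_\ep(v)=b\,\eta_\ep(e_{U_\phi\cap L_\ep}v)$, which lies in the image of $m$.
\end{proof}

\subsection{Congruence subgroups}\label{Sec:Cong}

Let $J$ be a nilpotent ideal of $A$ and $N=1+J$. Replacing every group by its intersection with $N$ gives adjoint functors between $\Rep L_N$ and $\Rep N$, which we also denote by $i_\be$ and $r_\be$. Lemma \ref{Lem:Basic} holds for them with the same proof. The new feature is that multiplication $U_N\times L_N\times V_N\to N$ is bijective, by Gaussian elimination.

\begin{lem}\label{Lem:Iwahori}
The functor $i_\be$ defines an injection $\Irr L_N\to\Irr N$. If $\rho=i_\be\tau$, then $r_\be\rho\cong\tau$, and $\tau$ occurs exactly once in each of $\rho^{U_N}$ and $\rho^{V_N}$. All other irreducible representations of $N$ are killed by $r_\be$.
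\end{lem}
\begin{proof}
The groups $L_NU_N$ and $L_NV_N$ have a single double coset and intersect in $L_N$. So for $\tau,\tau'\in\Irr L_N$,
\begin{equation*}
\dim\Hom_N\left(\Ind_{L_NU_N}^N\tau,\ \Ind_{L_NV_N}^N\tau'\right)=\delta_{\tau,\tau'}.
\end{equation*}
The representation $i_\be\tau$ is a summand of both inductions of $\tau$. It is non-zero because $e_{U_N}e_\tau e_{V_N}\neq0$, by uniqueness of the factorisation. It is therefore irreducible, occurs once in each induction, and determines $\tau$. The remaining claims follow by adjunction.
\end{proof}

We say that $\rho\in\Irr N$ \emph{splits along} $\be$ if it is of the form $i_\be\tau$.

\section{Inertia rings}\label{Sec:Inertia}

In this section we prove Theorem \ref{Thm:Inertia}. We construct an additive category in Section \ref{Sec:Pairs} and show in Section \ref{Sec:Split} that its idempotents split. The ring $A_\rho$ will be an endomorphism ring in this category. A finite ring is the product of its primary parts, so we may and do assume that $|A|$ is a power of a prime $p$.

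Fix a nilpotent ideal $J$. For finitely generated projective right $A$-modules $P$ and $Q$, put $J(P,Q)=\Hom(P,QJ)$ and $N_P=1+J(P,P)$. This is a $p$-group, and $N_A=1+J$. For $\rho\in\Irr N_P$ and $\rho'\in\Irr N_{P'}$ define
\begin{equation*}
\rho\boxplus\rho'=i(\rho\boxtimes\rho')\in\Irr N_{P\oplus P'}.
\end{equation*}
This operation commutes with transport along isomorphisms of modules. It is associative and commutative by Lemma \ref{Lem:Basic}. By Lemma \ref{Lem:Iwahori} it satisfies \emph{cancellation}: for a fixed direct sum decomposition, $\rho\boxplus\rho'$ determines both $\rho$ and $\rho'$.

\paragraph{Informal description.} One should think of $\rho$ as an operator on $P$, and of $\boxplus$ as the block sum. A map $f:P\to P'$ intertwines two operators exactly when the elementary matrix $1+f$ commutes with their block sum. This criterion mentions only automorphisms and sums, so it still makes sense when there is no operator.

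\subsection{The category of pairs}\label{Sec:Pairs}

\begin{defn}
A \emph{pair} $(P,\rho)$ consists of a finitely generated projective $A$-module $P$ and a class $\rho\in\Irr N_P$. A \emph{morphism} $(P,\rho)\to(P',\rho')$ is a module map $f:P\to P'$ such that the automorphism $1+f$ of $P\oplus P'$ fixes $\rho\boxplus\rho'$.
\end{defn}

The least obvious of the category axioms is the existence of identities.

\begin{lem}\label{Lem:Identity}
For every pair $(P,\rho)$, the automorphism $u=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ of $P\oplus P$ fixes $\rho\boxplus\rho$.
\end{lem}
\begin{proof}
In this proof $L$, $U$ and $V$ denote subgroups of $N_{P\oplus P}$. Put $\tau=\rho\boxtimes\rho$ and $\Pi=i\tau$. For $x\in J(P,P)$ and $g=1-x$ we have
\begin{equation*}
u\begin{pmatrix}1&0\\x&1\end{pmatrix}u^{-1}
=\begin{pmatrix}1+x&-x\\x&1-x\end{pmatrix}
=\begin{pmatrix}1&-xg^{-1}\\0&1\end{pmatrix}
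\begin{pmatrix}g^{-1}&0\\0&g\end{pmatrix}
\begin{pmatrix}1&0\\g^{-1}x&1\end{pmatrix}.
\end{equation*}
Averaging over $x$ gives
\begin{equation}\label{Eq:Flip}
e_U\,(ue_Vu^{-1})\,e_V=z\,e_Ue_V,\qquad z=\frac1{|N_P|}\sum_{g\in N_P}(g^{-1},g)\in\C[L].
\end{equation}
By Schur orthogonality, $z$ acts on $\rho\boxtimes\rho$ as the flip of the two factors divided by $\dim\rho$. In particular it is invertible on $e_Ue_V\Pi\cong\tau$. Multiplying Eq.~\ref{Eq:Flip} by $e_\tau$, we see that $e_\tau e_U(ue_Vu^{-1})$ is non-zero on $\Pi$.

Now $u$ normalises $LU$ and acts trivially on $LU/U$, so it commutes with $e_\tau e_U$. Hence $u(e_\tau e_Ue_V)u^{-1}$ is non-zero on $\Pi$. This says that $\tau$ occurs in the reduced restriction of the irreducible representation $n\mapsto\Pi(unu^{-1})$. By Lemma \ref{Lem:Iwahori} that representation is $i\tau=\Pi$.
\end{proof}

\begin{prop}\label{Prop:Additive}
Pairs form an additive category, with addition and composition inherited from module maps. Moreover:
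\begin{enumerate}
\item every element of $J(P,P')$ is a morphism $(P,\rho)\to(P',\rho')$;
\item the direct sum of $(P,\rho)$ and $(P',\rho')$ is $(P\oplus P',\rho\boxplus\rho')$;
\item a module isomorphism $g:P\to P'$ is an isomorphism of pairs if and only if it carries $\rho$ to $\rho'$.
\end{enumerate}
\end{prop}
\begin{proof}
The map $f\mapsto1+f$ is a group homomorphism, so the morphisms form a subgroup of $\Hom(P,P')$. This subgroup contains $J(P,P')$ because inner automorphisms fix every representation. Identities are morphisms by Lemma \ref{Lem:Identity}.

Let $f:(P_1,\rho_1)\to(P_2,\rho_2)$ and $g:(P_2,\rho_2)\to(P_3,\rho_3)$ be morphisms. The automorphisms $1+f$ and $1+g$ of $P_1\oplus P_2\oplus P_3$ both fix $\rho_1\boxplus\rho_2\boxplus\rho_3$. So does their commutator, which by the Steinberg relation is
\begin{equation*}
(1+g)(1+f)(1-g)(1-f)=1+gf.
\end{equation*}
Cancelling $\rho_2$ shows that $1+gf$ fixes $\rho_1\boxplus\rho_3$. Thus $gf$ is a morphism.

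The inclusion $P\to P\oplus P'$ and the projection $P\oplus P'\to P$ are morphisms, because the corresponding elementary matrices fix $(\rho\boxplus\rho)\boxplus\rho'$ by Lemma \ref{Lem:Identity}. The same holds for $P'$, which proves (2).

If $g$ carries $\rho$ to $\rho'$, then transporting Lemma \ref{Lem:Identity} along $g$ shows that $g$ and $g^{-1}$ are morphisms. Conversely, if both are morphisms then $\rho\boxplus\rho'$ is fixed by
\begin{equation*}
\begin{pmatrix}1&0\\g&1\end{pmatrix}\begin{pmatrix}1&-g^{-1}\\0&1\end{pmatrix}\begin{pmatrix}1&0\\g&1\end{pmatrix}=\begin{pmatrix}0&-g^{-1}\\g&0\end{pmatrix}.
\end{equation*}
This matrix carries $\rho\boxplus\rho'$ to $g^{-1}\rho'\boxplus g\rho$, so $g\rho=\rho'$ by cancellation.
\end{proof}

\subsection{Idempotents split}\label{Sec:Split}

We detect splittings using automorphisms of order prime to $p$.

\begin{lem}\label{Lem:Coprime}
Let $\be$ be a decomposition of $\End(Q)$ and put $N=N_Q$. Suppose that $s\in L_\be$ has order prime to $p$ and that $C_N(s)\subset L_\be$. Then every $\rho\in\Irr N$ fixed by $s$ splits along $\be$.
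\end{lem}
\begin{proof}
The centralisers of $s$ in $N$ and in $L_N$ agree. By (F3), $s$ has equally many fixed points on $\Irr L_N$ and on $\Irr N$. The equivariant injection $i_\be$ is therefore a bijection on fixed points.
\end{proof}

For odd $p$, the next proposition follows at once by taking $s=1-2\ep$. The argument below uses three copies of the pair and works for every $p$.

\begin{prop}\label{Prop:Split}
If $\ep$ is an idempotent endomorphism of a pair $(P,\rho)$, then $\rho$ splits along $\ep$.
\end{prop}
\begin{proof}
Put $P_1=\ep P$ and $P_2=\ep^\perp P$, and choose $m\geq1$ with $p^mA=0$. For $d=2,3$ choose $s_d\in\GL_d(\Z/p^m)$ of order $p^d-1$ lifting a generator of $\F_{p^d}^\times\subset\GL_d(\F_p)$. Consider the automorphism $s=(1,s_2,s_3)$ of
\begin{equation*}
P^3=P_1\oplus P_1^2\oplus P_2^3,
\end{equation*}
where the first summand lies in the first copy of $P$. The matrix entries of $s$ and $s^{-1}$ lie in $\Z\ep+\Z\ep^\perp$, so they are endomorphisms of $(P,\rho)$. By Proposition \ref{Prop:Additive}, $s$ fixes $\rho^{\boxplus3}$.

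The characteristic polynomials of $1$, $s_2$ and $s_3$ are irreducible modulo $p$ and have distinct degrees, so they are pairwise comaximal. The projections onto the three summands are therefore polynomials in $s$, and Lemma \ref{Lem:Coprime} applies. Together with the symmetric argument, it gives
\begin{equation*}
\rho^{\boxplus3}=\alpha\boxplus\alpha'\boxplus\theta_2=\theta_1\boxplus\beta\boxplus\beta',
\end{equation*}
where $\alpha,\alpha',\theta_1$ belong to $P_1,P_1^2,P_1^3$ and $\beta,\beta',\theta_2$ belong to $P_2,P_2^2,P_2^3$. Cancellation along $P_1^3\oplus P_2^3$ gives $\theta_2=\beta\boxplus\beta'$. Hence
\begin{equation*}
\rho\boxplus\rho^{\boxplus2}=(\alpha\boxplus\beta)\boxplus(\alpha'\boxplus\beta'),
\end{equation*}
and cancellation along $P\oplus P^2$ gives $\rho=\alpha\boxplus\beta$.
\end{proof}

\begin{defn}
The \emph{inertia ring} $A_\rho\subset A$ of $\rho\in\Irr(1+J)$ is the endomorphism ring of the pair $(A,\rho)$. Explicitly, $a\in A_\rho$ if and only if $\left(\begin{smallmatrix}1&0\\a&1\end{smallmatrix}\right)$ fixes $\rho\boxplus\rho$.
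\end{defn}

The following statement contains Theorem \ref{Thm:Inertia}.

\begin{thm}\label{Thm:Ring}
The subring $A_\rho$ contains $J$ and satisfies $A_\rho^\times=G_\rho$. The representation $\rho$ splits along a decomposition $\be$ if and only if every term of $\be$ lies in $A_\rho$. In that case the groups $L$, $U$, $V$ attached to $\be$ in the ring $A_\rho$ are $L_\rho$, $U_\rho$, $V_\rho$.
\end{thm}
\begin{proof}
The first sentence is Proposition \ref{Prop:Additive}(1) and (3). If $\rho$ splits along $\be$, then each $\ep_a$ is the composite of a projection and an inclusion of pairs. The converse follows by applying Proposition \ref{Prop:Split} repeatedly. The last claim holds because a unit of a finite ring which lies in a subring is a unit of that subring.
\end{proof}

\section{Mackey squares are adjointable}\label{Sec:Mackey}

We now prove that $\cM(A)$ is always adjointable. In Section \ref{Sec:Clifford} we decompose it into pieces of the Mackey squares of the inertia rings. This allows an induction on $|A|$, except when $A_\rho=A$. That case is reduced to finite fields in Section \ref{Sec:Invariant}. As before, $|A|$ is a power of $p$, $J$ is a nilpotent ideal and $N=1+J$.

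\subsection{Passing to the inertia ring}\label{Sec:Clifford}

The compatibility of reduced restriction with Clifford theory was discovered by Crisp--Meir--Onn \cite{CMO1}. We need a version which keeps track of the exchange isomorphism.

\begin{lem}\label{Lem:Clifford}
Let $\be$ be a decomposition, $\tau\in\Irr L_N$ and $\rho=i_\be\tau$. Then $L_\rho$ is the stabiliser of $\tau$ in $L$, and for $\pi\in\Rep G$ multiplication by $e_\rho$ is an isomorphism of $L_\rho$-modules
\begin{equation*}
(r_\be\pi)_\tau\longrightarrow e_{U_\rho}e_{V_\rho}\pi_\rho.
\end{equation*}
These isomorphisms are compatible with restriction in stages. In the situation of Lemma \ref{Lem:Basic}(2), they carry $b$ to $[X:X_\rho]^{-1}e_{X_\rho}$.
\end{lem}
\begin{proof}
The first claim holds because $i_\be$ is injective and $L$-equivariant. By Lemma \ref{Lem:Iwahori}, the elements $e_\tau e_{U_N}e_{V_N}$ and $e_\rho e_{U_N}e_{V_N}$ act identically on every irreducible representation of $N$. Multiplying by $e_U$ on the left and $e_V$ on the right gives
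\begin{equation}\label{Eq:A}
e_\tau e_Ue_V=e_Ue_\rho e_V.
\end{equation}
Since $e_\rho ge_\rho=0$ for $g\notin G_\rho$, every subgroup $H\subset G$ satisfies
\begin{equation}\label{Eq:B}
e_\rho e_He_\rho=[H:H_\rho]^{-1}e_{H_\rho}e_\rho.
\end{equation}
The space $e_\rho e_V\pi$ consists of $V_\rho$-fixed vectors of $\pi_\rho$, and by Eq.~\ref{Eq:B} it contains all of them. Put $W=e_{U_\rho}e_{V_\rho}\pi_\rho$. Then Eq.~\ref{Eq:A} gives $(r_\be\pi)_\tau=e_UW$. By Eq.~\ref{Eq:B}, $e_\rho e_U$ acts on $W$ by a non-zero scalar, so $e_\rho:e_UW\to W$ is bijective.

Let $\bd$ be as in Lemma \ref{Lem:Basic}(1), let $\theta=r_\bd\rho$, and take $x\in(r_\be\pi)_\tau$. Applying the isomorphism first in $A_\bd$ and then in $A$ sends $x$ to $e_\rho e_\theta x$. The space $W$ is contained in its analogue for $\bd$, which is $\theta$-isotypic. Hence $e_\rho e_\theta x=e_\theta e_\rho x=e_\rho x$, which is the compatibility with stages.

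Finally, let $\bd$ merge the two exchanged terms and put $Y=X_{a,a+1}$. Then $x=e_\tau e_Yx$, so Eq.~\ref{Eq:A} in the ring $A_\bd$ gives $e_Xx=e_\tau e_Xe_Yx=e_Xe_\theta x$. The stabiliser of $\theta$ in $X$ is $X_\rho$, so Eq.~\ref{Eq:B} gives
\begin{equation*}
e_\theta e_Xx=[X:X_\rho]^{-1}e_{X_\rho}e_\theta x.
\end{equation*}
Multiplying by $e_\rho$ proves the last claim.
\end{proof}

Let $n\leq2$. An $n$-tuple $t$ of commuting idempotents determines a decomposition, as in Eq.~\ref{Eq:Four}, whose group $L_t$ is the stabiliser of $t$. If $t$ lies in $A_\rho$ then $r_t\rho$ is an irreducible representation of $L_t\cap N$. Let
\begin{equation*}
\cC_n(A_\rho\,|\,\rho)\subset\cC_n(A_\rho)
\end{equation*}
be the full subcategory of bundles whose fibre at every $t$ is $r_t\rho$-isotypic. By Lemma \ref{Lem:Clifford}, these subcategories form a subsquare $\cM(A_\rho\,|\,\rho)$ of $\cM(A_\rho)$.

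\begin{prop}\label{Prop:Sum}
After composing $b$ with an automorphism of the identity functor of $\cC_2(A)$, there is an equivalence of squares
\begin{equation*}
\cM(A)\simeq\bigoplus_{\rho\in\Irr(N)/G}\cM(A_\rho\,|\,\rho).
\end{equation*}
Moreover, $\cM(A_\rho\,|\,\rho)$ is a direct summand of $\cM(A_\rho)$.
\end{prop}
\begin{proof}
Decompose each fibre into its isotypic components under $L_t\cap N$. An object of $\cC_n(A)$ is then the same as an equivariant bundle on the set of pairs $(t,\tau)$, with $\tau\in\Irr(L_t\cap N)$, whose fibre at $(t,\tau)$ is $\tau$-isotypic. By Theorem \ref{Thm:Ring}, the map $(t,\tau)\mapsto(i_t\tau,t)$ is an equivariant bijection onto the set of $(\rho,t)$ such that $t$ lies in $A_\rho$. Restricting to orbit representatives $\rho$ gives
\begin{equation*}
\cC_n(A)\simeq\bigoplus_\rho\cC_n(A_\rho\,|\,\rho).
\end{equation*}

Apply Lemma \ref{Lem:Clifford} in $A$ and in the rings $A_\ep$. By the last sentence of Theorem \ref{Thm:Ring}, it identifies $r$, $r'$ and $r''$ with the corresponding functors for the rings $A_\rho$. It also identifies the exchange isomorphisms, up to the factor $[X:X_\rho]$. This factor depends only on the $G$-orbit of $(\rho,\ep,\phi)$, so it defines an automorphism of the identity functor.

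For the last claim, apply the decomposition to the ring $A_\rho$ with its ideal $J$. There $\rho$ is invariant, and its inertia ring is again $A_\rho$.
\end{proof}

\subsection{Invariant representations}\label{Sec:Invariant}

When $A_\rho=A$ we will remove $\rho$ by tensoring with an extension. We first determine which extensions are compatible with reduced restriction.

\begin{lem}\label{Lem:Tensor}
Let $\rho=i_\be\tau$, and let $\tilde\rho$ be an extension of $\rho$ to $G$.
\begin{enumerate}
\item The group $U$ acts on $e_\tau e_{U_N}\tilde\rho$ by an $L$-invariant character $\psi_U$ of $U/U_N$. Likewise $V$ acts on $e_\tau e_{V_N}\tilde\rho$ by an $L$-invariant character $\psi_V$ of $V/V_N$.
\item We have $r_\be\tilde\rho\neq0$ if and only if $\psi_U$ and $\psi_V$ are trivial.
\item In that case $r_\be\tilde\rho$ extends $\tau$, and $r_\be(\tilde\rho\otimes\bar\pi)=r_\be\tilde\rho\otimes r_\be\bar\pi$ for every $\bar\pi\in\Rep(G/N)$. The exchange isomorphisms act on this space as $b\otimes b$.
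\end{enumerate}
\end{lem}
\begin{proof}
Put $E_U=e_\tau e_{U_N}$ and $E_V=e_\tau e_{V_N}$. By Lemma \ref{Lem:Iwahori}, $E_U\tilde\rho\cong\tau$ as an $L_N$-module. The idempotent $E_U$ commutes with $L$, which fixes $\tau$. Since $[U,L_N]\subset U_N$, it also commutes with $U$, and the actions of $U$ and $L_N$ on its image commute. Schur's lemma now gives (1).

On $\tilde\rho$ we have $e_{U_N}e_{V_N}=E_UE_V$, with image $E_U\tilde\rho$. So $e_Ue_V$ acts on $\tilde\rho\otimes\bar\pi$ as
\begin{equation*}
E_UE_V\otimes\Big(\frac1{|U|}\sum_{u\in U}\psi_U(u)u\Big)\Big(\frac1{|V|}\sum_{v\in V}\psi_V(v)v\Big).
\end{equation*}
Taking $\bar\pi$ trivial gives (2), and the general case gives the first sentence of (3).

For the exchange isomorphism, merge the two terms into a decomposition $\bd$ and apply (1) and (2) to $r_\bd\tilde\rho$ in the ring $A_\bd$. This shows that $X$ fixes $e_{X_N}w$ for every $w\in r_\be\tilde\rho$. Hence $e_X(w\otimes y)=e_X(e_{X_N}w\otimes y)=e_Xw\otimes e_Xy$.
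\end{proof}

From now on $J=\rad A$, and a bar denotes reduction modulo $J$.

\begin{prop}\label{Prop:Extend}
If $A_\rho=A$, then $\rho$ has an extension $\tilde\rho$ to $G$ such that $r_\be\tilde\rho\neq0$ for every decomposition $\be$.
\end{prop}
\begin{proof}
The pair $(A,\rho)^{\oplus5}$ has endomorphism ring $M_5(A)$, so $\rho^{\boxplus5}$ is invariant under $\GL_5(A)$. The quotient $\GL_5(\bar A)$ is a product of groups $\GL_m(\F_q)$ with $m\geq5$. The product of the subgroups $\SL_m(\F_q)$ has index prime to $p$, and has trivial Schur multiplier by (F4). By (F2), $\rho^{\boxplus5}$ extends to its preimage, and hence to the preimage of a Sylow $p$-subgroup. It extends to the preimages of the other Sylow subgroups by coprimality. So it has an extension $\lambda$ to $\GL_5(A)$.

We claim the following. Suppose that $Q=Q_1\oplus Q_2$, that $A^2$ is a summand of $Q_2$, and that $\kappa\in\Rep\Aut(Q)$ extends $\rho_1\boxplus\rho_2$. Then $r\kappa=\kappa_1\boxtimes\kappa_2$, where $\kappa_a$ extends $\rho_a$.

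By Lemma \ref{Lem:Tensor} it suffices to show that $\psi_U$ and $\psi_V$ are trivial. The first is a character of $\Hom(\bar Q_2,\bar Q_1)$ which kills $f(g-1)$ for every $f$ and every $g\in\Aut(\bar Q_2)$. Each simple module occurs at least twice in $\bar Q_2$. So the identity of $\bar Q_2$ is a sum of products of two off-diagonal matrix units, and each such matrix unit has the form $g-1$. Hence $\psi_U$ is trivial. The same argument applies to $\psi_V$, proving the claim.

Applied to $A^5=A\oplus A^4$, the claim gives $r\lambda=\tilde\rho\boxtimes\lambda'$, where $\tilde\rho$ extends $\rho$. Now let $\be$ be any decomposition of $A$. By Theorem \ref{Thm:Ring}, $\rho$ splits along $\be$. Use the claim to split the summands $\ep_1A,\dots,\ep_kA$ off $A^5$ one at a time. By Lemma \ref{Lem:Basic}(1), the reduced restriction of $\lambda$ along $\ep_1A\oplus\dots\oplus\ep_kA\oplus A^4$ is non-zero. By the same lemma it equals $r_\be\tilde\rho\boxtimes\lambda'$.
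\end{proof}

\begin{cor}\label{Cor:Base}
If $A_\rho=A$, then $\cM(A\,|\,\rho)$ is equivalent to $\cM(\bar A)$.
\end{cor}
\begin{proof}
Decompositions lift from $\bar A$ to $A$, uniquely up to conjugation by $N$. So the $G$-orbits of commuting tuples $t$ in $A$ correspond to the $\bar A^\times$-orbits of commuting tuples in $\bar A$, and $L_t/(L_t\cap N)=L_{\bar t}$.

Choose $\tilde\rho$ as in Proposition \ref{Prop:Extend}. For $n=0,1,2$ define $\cC_n(\bar A)\to\cC_n(A\,|\,\rho)$ by pulling back and tensoring with $\tilde\rho$, $r\tilde\rho$ and $r'r\tilde\rho$ respectively. We identify the last bundle with $r''r\tilde\rho$ by $b$. The fibre of each of these bundles at $t$ extends $r_t\rho$, so the three functors are equivalences by (F1). Lemma \ref{Lem:Tensor}(3), applied in $A$ and in the rings $A_\ep$, shows that they commute with $r$, $r'$, $r''$ and $b$.
\end{proof}

\begin{thm}\label{Thm:Mackey}
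The Mackey square of every finite ring is adjointable.
\end{thm}
\begin{proof}
Splitting $A$ into its primary parts, we may assume that $|A|$ is a prime power. We argue by induction on $|A|$, with $J=\rad A$. By Proposition \ref{Prop:Sum} it suffices to treat each $\cM(A_\rho\,|\,\rho)$. If $A_\rho\neq A$, this square is a summand of $\cM(A_\rho)$, which is adjointable by induction. If $A_\rho=A$, it is adjointable by Corollary \ref{Cor:Base} and Lemma \ref{Lem:Field}.
\end{proof}

\section{The Hall bimonoidal category}\label{Sec:Hall}

We return to the additive category $\cA$. In Section \ref{Sec:Bimon} we assemble the Mackey squares of its endomorphism rings into a bimonoidal structure and decategorify. Section \ref{Sec:Cusp} treats group algebras and cuspidal representations.

\subsection{The bimonoidal structure and its Grothendieck group}\label{Sec:Bimon}

Identify $\cH(\cA)^{\boxtimes n}$ with the category of finitely supported local systems on the groupoid of $n$-tuples of objects of $\cA$. Define
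\begin{equation*}
\Delta:\cH(\cA)\to\cH(\cA)^{\boxtimes2},\qquad(\Delta\pi)(M_1,M_2)=e_Ue_V\,\pi(M_1\oplus M_2),
\end{equation*}
with counit given by evaluation at $0$. Its left adjoint is the reduced product $\mu$.

\begin{proof}[Proof of Theorem \ref{Thm:Main}]
By Lemma \ref{Lem:Basic}(1), all iterates of $\Delta$ with $n$ outputs give the same subspace of $\pi(M_1\oplus\dots\oplus M_n)$. So $\Delta$ is coherently coassociative. The exchange isomorphism is a braiding for it. Indeed, the two hexagon axioms are the identities
\begin{equation*}
e_{X_{31}}e_{X_{32}}=e_{1+\ep_3A(\ep_1+\ep_2)},\qquad e_{X_{31}}e_{X_{21}}=e_{1+(\ep_2+\ep_3)A\ep_1}
\end{equation*}
for $A=\End(M_1\oplus M_2\oplus M_3)$.

By the dual of (\cite{JS} \S5), the braiding makes $\Delta$ a strong comonoidal functor, and makes $\cH(\cA)$ a pseudocomonoid in comonoidal categories. The structure isomorphism of $\Delta$ is
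\begin{equation*}
b:(\Delta\boxtimes\Delta)\Delta\ \Rightarrow\ \mathrm{flip}_{23}\,(\Delta\boxtimes\Delta)\Delta.
\end{equation*}
By doctrinal adjunction \cite{Kelly}, the adjunction $\mu\dashv\Delta$ lifts to comonoidal categories and strong comonoidal functors provided that the mates of the structure isomorphisms are invertible. The same applies to the counit and its left adjoint. The left adjoints then form a pseudomonoid in comonoidal categories, as required.

The mates involving the counit are invertible because $M_1\oplus M_2=0$ forces $M_1=M_2=0$. The remaining one is the mate of $b$,
\begin{equation*}
(\mu\boxtimes\mu)\,\mathrm{flip}_{23}\,(\Delta\boxtimes\Delta)\ \Rightarrow\ \Delta\mu.
\end{equation*}
Since idempotents split in $\cA$, the groupoid of pairs of objects with sum isomorphic to $M$ is equivalent to the action groupoid of $\Aut(M)$ on the idempotents of $\End(M)$. In the same way, quadruples of objects correspond to commuting pairs of idempotents. The square filled by $b$ is therefore $\bigoplus_{[M]}\cM(\End M)$, and its mate is invertible by Theorem \ref{Thm:Mackey}.
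\end{proof}

A \emph{PSH algebra} is a connected graded Hopf algebra over $\Z$ with a homogeneous basis in which the structure maps have non-negative coefficients, and for which product and coproduct, and unit and counit, are mutually adjoint. Zelevinsky proved (\cite{Zel} 2.2, 3.1) that every PSH algebra is a tensor product of copies of $\Lambda$ with its Schur basis. There is one copy for each primitive basis element, and that element corresponds to the Schur function $s_{(1)}$.

\begin{proof}[Proof of Theorem \ref{Thm:Class}]
The category $\cA$ is Krull--Schmidt, so we may grade $K_0(\cH(\cA))$ by the number of indecomposable summands. By Theorem \ref{Thm:Main} it is a connected graded bialgebra, hence a Hopf algebra. Its structure maps come from adjoint functors between semisimple categories, so it is a PSH algebra. The primitive basis elements are the cuspidal representations, and Zelevinsky's theorem gives the isomorphism. The representation labelled by $\lambda$ is a constituent of $\prod_cc^{|\lambda(c)|}$, so it is supported on $\bigoplus_cM_c^{\oplus|\lambda(c)|}$.

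For the last statement, let $J$ be a nilpotent ideal of a ring $A$ of prime power order. Reduced restriction commutes with inflation from $A/J$, since $U$ and $V$ surject onto their counterparts. Suppose that $\sigma\in\Rep L$ is trivial on $L_N$. Lemma \ref{Lem:Clifford}, with $\tau$ and $\rho$ trivial, shows that every irreducible $\pi$ with $\Hom_L(\sigma,r_\be\pi)\neq0$ is trivial on $N$. So reduced induction also commutes with inflation.

Let $\mathfrak p$ be the maximal ideal of $\fo$. The PSH algebras of the categories of free $\fo/\mathfrak p^\ell$-modules of finite rank therefore form an increasing chain, compatibly with their bases. Their union is a PSH algebra, and its basis consists of the smooth irreducible representations of the groups $\GL_n(\fo)$.
\end{proof}

\subsection{Group algebras and cuspidal representations}\label{Sec:Cusp}

Let $|A|$ be a power of $p$. A \emph{chain} is a sequence $(A_t,\rho_t)_{t\geq0}$ with $A_0=A$ and
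\begin{equation*}
\rho_t\in\Irr(1+\rad A_t),\qquad A_{t+1}=(A_t)_{\rho_t},\qquad\rho_{t+1}\text{ lying over }\rho_t.
\end{equation*}
The last condition makes sense because $\rad A_t$ is a nilpotent ideal of $A_{t+1}$, and so is contained in $\rad A_{t+1}$. Every chain is eventually constant, with a value $(B,\rho)$ satisfying $B_\rho=B$. Write $\bar B=B/\rad B$, and choose an extension $\tilde\rho$ to $B^\times$ as in Proposition \ref{Prop:Extend}.

\begin{proof}[Proof of Theorem \ref{Thm:Morita}]
The irreducible representations of a $p$-group over $k$ correspond to the complex ones, compatibly with conjugation and restriction. Reducing a stable lattice if $k$ has positive characteristic, we also obtain $\tilde\rho$ over $k$.

The group $A_t^\times$ permutes the orthogonal idempotents $e_{\rho_t}$, with stabilisers $A_{t+1}^\times$. Each $e_{\rho_t}$ is the sum of the $e_{\rho_{t+1}}$ with $\rho_{t+1}$ lying over $\rho_t$. Hence $k[A^\times]$ is the product, over conjugacy classes of chains, of the matrix algebras of size $[A^\times:B^\times]$ over $k[B^\times]e_\rho$.

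The map $g\mapsto\tilde\rho(g)\otimes\bar g$ defines a homomorphism
\begin{equation*}
k[B^\times]e_\rho\longrightarrow\End_k(\rho)\otimes k[\bar B^\times].
\end{equation*}
It is surjective because $\rho$ is irreducible, and hence bijective by dimension. Finally, $\bar B$ is a product of matrix rings over finite fields.
\end{proof}

\begin{cor}
The irreducible complex representations of $A^\times$ are the representations $\Ind_{B^\times}^{A^\times}(\tilde\rho\otimes\bar\pi)$, one for each conjugacy class of chains and each $\bar\pi\in\Irr\bar B^\times$. Such a representation is cuspidal if and only if $\bar B\cong M_d(\F_q)$ for some $d$ and $q$, and $\bar\pi$ is a cuspidal representation of $\GL_d(\F_q)$.
\end{cor}
\begin{proof}
The first claim follows by iterating (F1). By Theorem \ref{Thm:Ring} and Lemma \ref{Lem:Clifford}, an irreducible representation $\pi$ of $A_t^\times$ lying over $\rho_t$ is cuspidal if and only if $\pi_{\rho_t}$ is cuspidal for $A_{t+1}$. By Lemma \ref{Lem:Tensor}, $\tilde\rho\otimes\bar\pi$ is cuspidal for $B$ if and only if $\bar\pi$ is cuspidal for $\bar B$. Reduced restriction along a central idempotent is the identity, so this forces $\bar B$ to be simple.
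\end{proof}

\begin{cor}
For $M\neq0$ in $\cA$, let $c(M)$ be the number of cuspidal representations of $\Aut(M)$. Let $a(M)$ be the number of conjugacy classes of automorphisms of $M$ which commute with no idempotent other than $0$ and $1$. Then
\begin{equation*}
a(M)=\sum_{k\geq1}\ \sum_{[M']:\ M'^{\oplus k}\cong M}c(M').
\end{equation*}
\end{cor}
\begin{proof}
Objects of $\cA$ equipped with an automorphism form a Krull--Schmidt category. So the generating series counting the conjugacy classes of the groups $\Aut(M)$ is $\prod_{M\neq0}(1-t^{[M]})^{-a(M)}$. By Theorem \ref{Thm:Class}, the series counting their irreducible representations is $\prod_{M\neq0}\prod_{k\geq1}(1-t^{k[M]})^{-c(M)}$. The two series agree, and comparing exponents gives the formula.
\end{proof}

\begin{thebibliography}{99}

\bibitem{CMO1}
Tyrone Crisp, Ehud Meir, and Uri Onn.
\newblock A variant of Harish-Chandra functors.
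\newblock {\em Journal of the Institute of Mathematics of Jussieu}, 18:993--1049, 2019.

\bibitem{CMO2}
Tyrone Crisp, Ehud Meir, and Uri Onn.
\newblock Principal series for general linear groups over finite commutative rings.
\newblock {\em Communications in Algebra}, 49, 2021.

\bibitem{CMO3}
Tyrone Crisp, Ehud Meir, and Uri Onn.
\newblock An inductive approach to representations of general linear groups over compact discrete valuation rings.
\newblock {\em Advances in Mathematics}, 440, 2024.

\bibitem{Dat}
Jean-Fran\c{c}ois Dat.
\newblock Finitude pour les repr\'esentations lisses de groupes $p$-adiques.
\newblock {\em Journal of the Institute of Mathematics of Jussieu}, 8:261--333, 2009.

\bibitem{D15}
Tobias Dyckerhoff.
\newblock Higher categorical aspects of Hall algebras.
\newblock {\em arXiv preprint arXiv:1505.06940}, 2015.

\bibitem{Green55}
James A. Green.
\newblock The characters of the finite general linear groups.
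\newblock {\em Transactions of the American Mathematical Society}, 80:402--447, 1955.

\bibitem{Green95}
James A. Green.
\newblock Hall algebras, hereditary algebras and quantum groups.
\newblock {\em Inventiones mathematicae}, 120:361--377, 1995.

\bibitem{HL}
Robert B. Howlett and Gustav I. Lehrer.
\newblock On Harish-Chandra induction and restriction for modules of Levi subgroups.
\newblock {\em Journal of Algebra}, 165:172--183, 1994.

\bibitem{Isaacs}
I. Martin Isaacs.
\newblock {\em Character Theory of Finite Groups}.
\newblock Academic Press, 1976.

\bibitem{JS}
Andr\'e Joyal and Ross Street.
\newblock Braided tensor categories.
\newblock {\em Advances in Mathematics}, 102:20--78, 1993.

\bibitem{Kelly}
G. Max Kelly.
\newblock Doctrinal adjunction.
\newblock In {\em Category Seminar}, Lecture Notes in Mathematics 420, pages 257--280. Springer, 1974.

\bibitem{Penney}
Mark D. Penney.
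\newblock The universal Hall bialgebra of a double $2$-Segal space.
\newblock {\em arXiv preprint arXiv:1711.10194}, 2017.

\bibitem{Steinberg}
Robert Steinberg.
\newblock Generators, relations and coverings of algebraic groups, II.
\newblock {\em Journal of Algebra}, 71:527--543, 1981.

\bibitem{Zel}
Andrey V. Zelevinsky.
\newblock {\em Representations of Finite Classical Groups: A Hopf Algebra Approach}.
\newblock Lecture Notes in Mathematics 869. Springer, 1981.

\end{thebibliography}

\end{document}
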